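\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=2.6cm,right=2.6cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\numberwithin{equation}{section}

\def\Ga{\Gamma}
\def\Fix{\operatorname{Fix}}
\def\Prim{\operatorname{Prim}}
\def\Ad{\operatorname{Ad}}
\def\Av{\operatorname{Av}}
\def\Mloc{\mathcal M_{\rm loc}}
\def\IE{\mathbb E}
\def\IZ{\mathbb Z}
\def\ol{\overline}

\title{The universal coefficient theorem for $C^*$-algebras generated by solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Ga$ be a countable virtually solvable group, of arbitrary derived length and rank. We prove that the $C^*$-algebra generated by any unitary representation of $\Ga$ satisfies the universal coefficient theorem. As a consequence, every simple quotient of $C^*(\Ga)$ embeds into a simple AF-algebra.
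\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{universal coefficient theorem} (UCT) of Rosenberg and Schochet \cite{RS} computes $KK$-theory from $K$-theory. A separable $C^*$-algebra $A$ satisfies the UCT if there is a natural exact sequence
\[
0\to \operatorname{Ext}(K_*(A),K_{*+1}(B))\to KK(A,B)\to\operatorname{Hom}(K_*(A),K_*(B))\to0
\]
for every separable $B$. The UCT is a hypothesis of the classification theorem for simple nuclear $C^*$-algebras and of the quasidiagonality theorem of \cite{TWW}. Whether every separable nuclear $C^*$-algebra satisfies it is a central open problem. A survey can be found in \cite[Section 3]{STW}.

The main tool for verifying the UCT is the Dirac-dual-Dirac method on Hilbert space. The work of Higson and Kasparov \cite{HK} gives the UCT for $C^*(\Ga)$ when $\Ga$ is amenable. Tu \cite{Tu} extended this to amenable Hausdorff groupoids, and Barlak and Li \cite{BL} to twisted \'etale ones. These arguments use the grading of the algebra by the group or groupoid.

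Passing to a quotient destroys the grading, and there is no known general way to recover the UCT. Indeed, every algebra is a quotient of its cone, so permanence under quotients is equivalent to the full UCT problem. This raises the question whether the algebra $C^*_\pi(\Ga)$ generated by a unitary representation $\pi$ of an amenable group satisfies the UCT. Eckhardt and Gillaspy \cite{EG} answered it for irreducible representations of finitely generated nilpotent groups. For virtually nilpotent groups, the UCT was left as a hypothesis in the classification result of \cite{EGM}. We answer the question for all solvable groups and all representations.

\begin{Thm}\label{main}
Let $\Ga$ be a countable group whose finitely generated subgroups are virtually solvable. Then $C^*_\pi(\Ga)$ satisfies the UCT for every unitary representation $\pi$ of $\Ga$.
\end{Thm}

No finiteness or linearity assumption is made on the terms of the derived series. Thus the theorem applies to free solvable groups, to iterated wreath products such as $\IZ\wr(\IZ\wr\IZ)$, and to solvable groups that are not residually finite. We do not settle the question for all amenable groups; see Remark \ref{limits}.

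\begin{Cor}\label{cor}
Let $\Ga$ be a countable virtually solvable group.
\begin{itemize}
\item[(1)] For every action of $\Ga$ on a second countable locally compact Hausdorff space $Y$, every quotient of $C_0(Y)\rtimes\Ga$ satisfies the UCT.
\item[(2)] Every quotient of $C^*(\Ga)$ with a faithful tracial state, and in particular every simple quotient, embeds into a simple unital AF-algebra.
\end{itemize}
\end{Cor}

Most of the work goes into a reduction theorem for extensions. Given a normal subgroup $N$, we call a subquotient of a group $C^*$-algebra \emph{$N$-tame} if, roughly, a subgroup of finite index fixes the irreducible representations of $N$ lying beneath it (Definition \ref{tame}).

\begin{Thm}\label{reduction}
Let $1\to N\to\Ga\to Q\to1$ be an extension of countable amenable groups with $Q$ virtually solvable. Suppose that, for every subgroup $L$ with $N\le L\le\Ga$, all $N$-tame subquotients of $C^*(L)$ satisfy the UCT. Then all quotients of $C^*(\Ga)$ satisfy the UCT.
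\end{Thm}

The strategy resembles, in outline, the work of Deng, Guo, Wang and Yu \cite{DGWY} on the coarse Novikov conjecture for FCE-by-FCE extensions, which builds on \cite{DWY}. They twist by the Hilbert space attached to the quotient, cut the twisted algebra into ideals that see only neighbourhoods of the kernel, treat the kernel separately, and paste. For us the analogue of the twisting step is supplied by the Higson--Kasparov theorem, in the form given in \cite{CEO,MN}. The new difficulty is that $C^*_\pi(\Ga)$ need not be graded by $Q$. We therefore choose the extension afresh on an ideal of each quotient, enlarging the kernel until the grading is restored. When an abelian factor of the derived series has infinite rank, such a maximal choice may not exist. In that case we exhaust a corner by subalgebras in which only finitely many kernels occur, and cut and paste along those.

We borrow three classical ideas. The Baire category arguments on pure states are in the spirit of Kishimoto \cite{Kis} and Olesen--Pedersen \cite{OP}. The use of unique state extensions follows Archbold--Spielberg \cite{AS}. The role of the FC-centre for nilpotent groups goes back to Howe \cite{Howe} and Carey--Moran \cite{CM}.

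Section \ref{sec:prelim} collects the permanence properties of the UCT and defines tame subquotients. Section \ref{sec:twist} treats extensions with virtually abelian quotient. Section \ref{sec:cut} contains the cutting and pasting argument and the proof of Theorem \ref{reduction}. In Section \ref{sec:proof} we study nilpotent normal subgroups and deduce Theorem \ref{main}.

\section{Preliminaries on the universal coefficient theorem}\label{sec:prelim}

Throughout, $\Ga$ is a countable amenable group and $[g,h]=ghg^{-1}h^{-1}$. Ideals are closed and two-sided. A bar over a product of subsets of a $C^*$-algebra denotes the closed linear span. If $D$ is a quotient of $C^*(\Ga)$ and $L\le\Ga$, then $D_L$ is the $C^*$-subalgebra generated by $L$.

A \emph{subquotient} of $C^*(\Ga)$ is an ideal $I$ in such a quotient $D$. It is separable and nuclear, and its ideals and quotients are again subquotients. We extend non-degenerate representations of $I$ to $D$ without comment. Replacing $D$ by its image in the multiplier algebra $\mathcal M(I)$ makes $I$ essential. If $\Ga$ is an increasing union of subgroups $L_i$, then
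\begin{equation}\label{union}
I=\ol{\textstyle\bigcup_i\, (I\cap D_{L_i})}.
\end{equation}
The spectrum $\widehat I$ is a Baire space \cite[\S3.4]{Dix}. We often use that a locally closed set with empty interior is nowhere dense.

\begin{Def}
A separable nuclear $C^*$-algebra is \emph{admissible} if all its quotients satisfy the UCT.
\end{Def}

\begin{Lem}\label{permanence}
\begin{itemize}
\item[(1)] Separable type I algebras are admissible. Admissibility passes to ideals, quotients, extensions, finite sums of ideals, separable Morita equivalent algebras, hereditary subalgebras, and closures of increasing sequences of subalgebras.
\item[(2)] A separable nuclear $C^*$-algebra is admissible if each of its non-zero quotients has a non-zero ideal satisfying the UCT.
\end{itemize}
\end{Lem}

\begin{proof}
By \cite{RS}, the class of separable nuclear algebras satisfying the UCT contains the type I algebras, is closed under Morita equivalence and sequential inductive limits, and has the two-out-of-three property for short exact sequences.

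A quotient $I/J$ of an ideal $I\subseteq A$ is the kernel of $A/J\to A/I$. A quotient of an extension, or of an increasing union, is an extension, or an increasing union, of quotients. A hereditary subalgebra is Morita equivalent to the ideal it generates. This gives (1).

For (2), let $A$ be a quotient of the given algebra. Every chain of ideals of $A$ has a countable subchain with the same closed union. By Zorn's lemma, some ideal $J$ is maximal among those satisfying the UCT. If $J\ne A$, the hypothesis applied to $A/J$ yields a larger one.
\end{proof}

Let $M\lhd L\le\Ga$, and let $C$ be an $L$-invariant ideal of $D_M$. Green's twisted crossed product $C\rtimes(L,M)$ is the universal completion of $\bigoplus_{t\in L/M}Ct$; see \cite{Green}. Since $L/M$ is amenable, it has a faithful conditional expectation $\IE$ onto $C$, and it contains $C\rtimes(F,M)$ whenever $M\le F\le L$. It maps onto the ideal $\ol{CL}$ of $D_L$. We say that $\ol{CL}$ is \emph{graded by $L/M$} if this map is injective.

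\begin{Thm}[\cite{HK}, {\cite[Corollary 9.4]{MN}}]\label{HK}
Suppose that $\ol{CL}$ is graded by $L/M$, and that $\ol{CF}$ satisfies the UCT for every finite subgroup $F/M$ of $L/M$. Then $\ol{CL}$ satisfies the UCT.
\end{Thm}

The cited result says that a crossed product of a separable algebra by a countable amenable group satisfies the UCT if the crossed products by all finite subgroups do. Twisted actions reduce to this case by stabilization \cite{PR}.

Call an irreducible representation of $D_M$ \emph{free} if it is inequivalent to its conjugate by every $t\in L\setminus M$.

\begin{Lem}\label{free}
\begin{itemize}
\item[(1)] A vector state of a free representation extends uniquely to a state of $D_L$.
\item[(2)] If every non-zero ideal of $C$ has a free irreducible representation, then $\ol{CL}$ is graded by $L/M$, and every non-zero ideal of $\ol{CL}$ has non-zero intersection with $C$.
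\end{itemize}
\end{Lem}

\begin{proof}
Let $\xi$ be the GNS vector of an extension. For $t\in L\setminus M$, the subspaces $\ol{D_M\xi}$ and $t\ol{D_M\xi}$ carry inequivalent irreducible representations of $D_M$, so they are orthogonal. Thus the extension vanishes on $D_Mt$, which proves (1).

In the same way, a vector state $\psi$ of a free representation of $C$ has $\psi\circ\IE$ as its only extension to $C\rtimes(L,M)$. Let $J$ be an ideal of $C\rtimes(L,M)$ with $J\cap C=0$. Then $\psi$ has an extension vanishing on $J$, so $\psi(\IE(J))=0$. The free representations of $C$ are jointly faithful. Hence $\IE(J)=0$ and $J=0$. Both assertions of (2) follow.
\end{proof}

\subsection{Tame subquotients}

Let $N$ be a normal subgroup of $\Ga$, and put $X_N=\Prim C^*(N)$. The group $\Ga$ acts on $X_N$ by conjugation. We say that $g\in\Ga$ \emph{fixes} a representation $\rho$ of $N$ if $\rho\circ\Ad g$ is equivalent to $\rho$.

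\begin{Def}
Let $\Fix(g)$ be the set of all $P\in X_N$ such that $g$ fixes every irreducible representation with kernel $P$. For $M\le\Ga$, put $\Fix(M)=\bigcap_{g\in M}\Fix(g)$. We write $\Fix_N$ when $N$ needs to be specified.
\end{Def}

Clearly $M$ acts trivially on $\Fix(M)$, and
\[
\Fix(N)=X_N,\qquad \Fix(\langle M,M'\rangle)=\Fix(M)\cap\Fix(M'),\qquad \Fix(tMt^{-1})=t\Fix(M).
\]
These sets are Borel by Lemma \ref{fixed} below.

Every representation of $C^*(N)$ has a \emph{spectral measure} on $X_N$ \cite{Glimm}. This is the unique projection-valued Borel measure that assigns to each open set the projection onto the essential subspace of the corresponding ideal. Its values are central in the von Neumann algebra generated by $N$. For every quotient $D$ of $C^*(\Ga)$ we thus obtain projections $1_E$ in the centre of $D_N^{**}\subseteq D^{**}$, with $t1_Et^{-1}=1_{tE}$. They are compatible with passing to quotients of $D$.

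\begin{Def}\label{tame}
A subset $C\subseteq D$ \emph{lies over} a Borel set $E\subseteq X_N$ if $1_Ec=c$ for all $c\in C$. A subquotient $I\subseteq D$ is \emph{$N$-tame} if it lies over $\Fix(\Ga_0)$ for some subgroup $\Ga_0$ of finite index in $\Ga$.
\end{Def}

One can always take $\Ga_0$ to be normal and to contain $N$. Tameness passes to ideals and quotients of $I$, and to $I\cap D_L$ when $N\le L\le\Ga$. The hypothesis of Theorem \ref{reduction} is therefore equivalent to the following.
\begin{itemize}
\item[$(\mathrm H_N)$] For $N\le L\le\Ga$, every $N$-tame subquotient of $C^*(L)$ is admissible.
\end{itemize}

\section{Extensions with virtually abelian quotient}\label{sec:twist}

Fix $N\lhd\Ga$ and a quotient $D$ of $C^*(\Ga)$. For $N\le M\le\Ga$, define
\[
A(M)=A_D(M)=\{a\in D_M : 1_{\Fix(M)}\,a=a\}.
\]
For every Borel set $E$, the projection $1_{E\cap\Fix(M)}$ commutes with $M$. Hence $A(M)$ is an ideal of $D_M$, and its elements commute with all the projections $1_E$. It follows that
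\begin{equation}\label{mult}
A(M)A(M')\subseteq A(\langle M,M'\rangle),\qquad tA(M)t^{-1}=A(tMt^{-1}).
\end{equation}
This section is devoted to the following result.

\begin{Thm}\label{abelianstep}
Assume $(\mathrm H_N)$. If $N\le M\lhd L\le\Ga$ and $L/M$ is virtually abelian, then $\ol{A(M)L}$ is admissible.
\end{Thm}

\subsection{Fixed sets and local multipliers}

The local multiplier algebra $\Mloc(B)$ is the inductive limit of the algebras $\mathcal M(J)$ over the essential ideals $J$ of $B$. We need two facts about a separable $C^*$-algebra $B$.
\begin{itemize}
\item If an automorphism fixes every point of a non-empty open subset of $\widehat B$, then on some non-zero invariant ideal $J$ it has the form $\Ad u\circ\exp\delta$, where $u\in\mathcal M(J)$ is unitary and $\delta$ is a $*$-derivation. See \cite[Theorem 6.6]{OP}, and also \cite[\S2]{KM}.
\item Every derivation of $B$ is implemented by an element of $\Mloc(B)$ \cite{Ped}.
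\end{itemize}

\begin{Lem}\label{fixed}
Let $B=C^*(N)$, $P\in X_N$ and $g\in\Ga$.
\begin{itemize}
\item[(1)] Let $T\subseteq\Ga$. If every irreducible representation with kernel $P$ is fixed by some element of $T$, then $P\in\Fix(t)$ for some $t\in T$.
\item[(2)] The set $\Fix(g)$ is a countable union of locally closed sets.
\item[(3)] If $P\in\Fix(g)$, then the automorphism of $B/P$ induced by $g$ is implemented by a unitary of $\Mloc(B/P)$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $\mathcal P$ be the Polish space of pure states of $B$, and let $\mathcal P_P$ be the closed subset of those vanishing on $P$. We use two standard facts from \cite[\S3.4]{Dix}. The map $\mathcal P\to X_N$ taking a state to the kernel of its GNS representation is continuous and open. The vector states of a family of irreducible representations are dense among the pure states vanishing on the intersection of their kernels. In particular, the states with GNS kernel exactly $P$ form a dense $G_\delta$ subset of $\mathcal P_P$.

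Choose a dense sequence $(u_k)$ in the unitary group of $B$, and put
\[
\mathcal C_k(g)=\{\phi\in\mathcal P:\|\phi\circ\Ad g-\phi\circ\Ad u_k\|\le1\}.
\]
These sets are closed. Pure states at distance less than $2$ are equivalent, and equivalent pure states are conjugate by a unitary of $B$. Hence $\bigcup_k\mathcal C_k(g)$ is exactly the set of pure states whose GNS representations are fixed by $g$.

For $\mathcal O$ in a countable basis of $\mathcal P$, define
\[
Y(g,k,\mathcal O)=\{P'\in X_N:\ \emptyset\ne\mathcal O\cap\mathcal P_{P'}\subseteq\mathcal C_k(g)\}.
\]
By the two standard facts, non-emptiness is an open condition on $P'$ and the inclusion is a closed condition. So $Y(g,k,\mathcal O)$ is locally closed. If $P'$ belongs to it, then every irreducible representation with kernel $P'$ has a vector state in $\mathcal O$, and is therefore fixed by $g$. Thus $Y(g,k,\mathcal O)\subseteq\Fix(g)$.

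Under the hypothesis of (1), the closed sets $\mathcal C_k(t)$, $t\in T$, cover a dense $G_\delta$ subset of $\mathcal P_P$. By Baire's theorem, $P\in Y(t,k,\mathcal O)$ for some $t,k,\mathcal O$. This proves (1). Taking $T=\{g\}$ shows that $\Fix(g)$ is the union of the sets $Y(g,k,\mathcal O)$, which proves (2).

If $P\in Y(g,k,\mathcal O)$, then $g$ fixes every point in the image of $\mathcal O\cap\mathcal P_P$, which is a non-empty open subset of the spectrum of $B/P$. Every non-zero ideal of $B/P$ is essential, so (3) follows from the two results quoted before the lemma.
\end{proof}

\subsection{Enlarging the kernel}

Let $C$ be an ideal of $A(M)$, and let $\sigma$ be an irreducible representation of $C$. The projections $\sigma(1_E)$ commute with $\sigma(C)$, so they are scalars. The kernel $P_\sigma$ of $\sigma$ on $C^*(N)$ is therefore prime, hence primitive, and the spectral measure of $\sigma$ is the point mass at $P_\sigma$. In particular $P_\sigma\in\Fix(M)$.

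If $J$ is the ideal of $C^*(N)$ corresponding to an open set $U$, then $\ol{JC}$ is an ideal of $C$ with spectrum $\{\sigma:P_\sigma\in U\}$. So the map $\sigma\mapsto P_\sigma$ is continuous. Moreover, an ideal of $C$ whose spectrum is mapped into a locally closed set $Y$ lies over $Y$.

\begin{Lem}\label{occur}
Let $\rho$ be an irreducible representation of $N$ with kernel $P_\sigma$. Then some irreducible representation of $C$ restricts on $N$ to a multiple of $\rho$.
\end{Lem}

\begin{proof}
Let $B=C^*(N)/P_\sigma$. Every non-zero ideal of $B$ acts non-degenerately in $\sigma$ and in $\rho$. So both extend to faithful representations of $R=\Mloc(B)$, and we regard $R$ as a subalgebra of $\sigma(B)''$.

For $g\in M$, Lemma \ref{fixed}(3) gives $\sigma(g)=w_gc_g$ with unitaries $w_g\in R$ and $c_g\in\sigma(B)'$. The centre of $\sigma(B)''$ commutes with $\sigma(M)$, so $\sigma(B)''$ is a factor. Consequently $g\mapsto c_g$ is a projective representation of the amenable group $M$, and the $C^*$-algebra $S$ it generates is nuclear.

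Multiplication is injective on the algebraic tensor product of a factor and its commutant. Since $S$ is nuclear, $C^*(R,S)\cong R\otimes_{\min}S$, and this algebra contains $\sigma(D_M)$. The representations $\rho\otimes\tau$, with $\tau$ an irreducible representation of $S$, are jointly faithful on it. So one of them is non-zero on $\sigma(C)$. The von Neumann algebra that $M$ generates in this representation contains $\rho(B)''\otimes1$, hence each $\rho(w_g)\otimes1$, and hence each $1\otimes\tau(c_g)$. Thus $\rho\otimes\tau$ is irreducible on $D_M$, and therefore on $C$.
\end{proof}

\begin{Pro}\label{baire}
Let $C$ be a non-zero ideal of $A(M)$ and let $T\subseteq\Ga$. Suppose that whenever an irreducible representation of $C$ restricts on $N$ to a multiple of an irreducible representation $\rho$, some element of $T$ fixes $\rho$. Then, for some $t\in T$, a non-zero ideal of $C$ lies over $\Fix(t)$. This ideal is contained in $A(\langle M,t\rangle)$.
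\end{Pro}

\begin{proof}
By Lemmas \ref{occur} and \ref{fixed}(1), every $P_\sigma$ lies in $\bigcup_{t\in T}\Fix(t)$. By Lemma \ref{fixed}(2), this is a countable union of locally closed sets, each contained in some $\Fix(t)$. Their preimages are locally closed and cover the Baire space $\widehat C$. So one of these preimages has non-empty interior, and this interior is the spectrum of the required ideal.
\end{proof}

\begin{Lem}\label{maximal}
Let $N\le M_0\lhd L\le\Ga$, with $L/M_0$ finitely generated and virtually abelian. Let $I$ be an ideal of $D_L$ with $I\cap A(M_0)\ne0$. Choose $M$ maximal such that $M_0\le M\le L$ and $C=I\cap A(M)\neq0$, and let $L'$ be the normalizer of $M$ in $L$. Then
\[
\ol{CD_LC}=\ol{CL'},
\]
and every non-zero ideal of $C$ has an irreducible representation that is free with respect to $L'$.
\end{Lem}

\begin{proof}
A maximal $M$ exists because subgroups of $L/M_0$ satisfy the ascending chain condition. By \eqref{mult},
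\[
CtC\subseteq\big(I\cap A(\langle M,tMt^{-1}\rangle)\big)t\qquad(t\in L).
\]
If $CtC\ne0$, maximality gives $tMt^{-1}\subseteq M$, and taking adjoints gives $t^{-1}Mt\subseteq M$. So $t\in L'$, which proves the first assertion.

Suppose that a non-zero ideal of $C$ has no free irreducible representation. Then Proposition \ref{baire} applies to it with $T=L'\setminus M$. We get $I\cap A(\langle M,t\rangle)\ne0$ for some $t\in T$, contrary to maximality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abelianstep}]
By Lemma \ref{permanence}(1), we may assume that $L/M$ is finitely generated. Let $I$ be a non-zero quotient of $\ol{A(M)L}$. It is an ideal in a quotient $D'$ of $D_L$, and it contains the image of $A(M)$. So $I\cap A_{D'}(M)\ne0$.

Lemma \ref{maximal}, applied in $D'$, gives subgroups $M\le M'\lhd L'\le L$ and a non-zero algebra $C=I\cap A_{D'}(M')$ such that $\ol{CL'}$ is hereditary in $I$. By Lemma \ref{free}(2), it is graded by $L'/M'$. If $F/M'$ is a finite subgroup of $L'/M'$, then $\ol{CF}$ is a subquotient of $C^*(F)$ lying over $\Fix(M')$. It is therefore $N$-tame, and satisfies the UCT by $(\mathrm H_N)$.

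By Theorem \ref{HK}, $\ol{CL'}$ satisfies the UCT, and so does the ideal of $I$ it generates. Lemma \ref{permanence}(2) completes the proof.
\end{proof}

\section{Cutting and pasting along an abelian factor}\label{sec:cut}

The next theorem moves tameness one step down a normal series.

\begin{Thm}\label{descent}
Let $N\le N'$ be normal subgroups of $\Ga$ with $N'/N$ abelian. If $(\mathrm H_N)$ holds, then every $N'$-tame subquotient of $C^*(\Ga)$ is admissible.
\end{Thm}

We first explain how it implies the reduction theorem.

\begin{proof}[Proof of Theorem \ref{reduction}]
Choose normal subgroups $N_0\ge N_1\ge\dots\ge N_d=N$ of $\Ga$ such that $N_0$ has finite index and each $N_j/N_{j+1}$ is abelian. Consider the following statement.
\begin{itemize}
\item[$(*_j)$] For $N\le L\le\Ga$, every $(L\cap N_j)$-tame subquotient of $C^*(L)$ is admissible.
\end{itemize}
The hypothesis is $(*_d)$. Theorem \ref{descent}, applied to $L$ and its normal subgroups $L\cap N_{j+1}\le L\cap N_j$, shows that $(*_{j+1})$ implies $(*_j)$. So $(*_0)$ holds. Since $N_0$ has finite index, $C^*(\Ga)$ itself is $N_0$-tame.
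\end{proof}

For the rest of this section, $N$ and $N'$ are as in Theorem \ref{descent}. The notations $\Fix$ and $A(M)$ refer to $N$ unless stated otherwise.

\begin{Lem}\label{detect}
Let $I'$ be a non-zero ideal of $D_{N'}$. Then $I'\cap A(M)\ne0$ for some $M$ with $N\le M\le N'$.
\end{Lem}

\begin{proof}
By \eqref{union}, there is a subgroup $N\le L\le N'$ with $L/N$ finitely generated and $I_1=I'\cap D_L\ne0$. Let $D'$ be the image of $D_L$ in $\mathcal M(I_1)$. Apply Lemma \ref{maximal} in $D'$, with $M_0=N$ and $I=D'$. It gives a subgroup $M$, necessarily normal in $L$, and the non-zero algebra $C=A_{D'}(M)$.

Since $I_1$ is essential in $D'$, the ideal $I_2=I_1\cap\ol{CL}$ is non-zero. By Lemma \ref{free}(2), $I_2\cap C\neq0$ in $D'$. Let $\psi$ be a vector state of a free irreducible representation of $I_2\cap C$, regarded as a state of $D_M$ through the map $D_M\to D'_M$.

Now view $I_2\subseteq I_1$ as an ideal of $D_L$. The state $\psi$ has an extension to $D_L$ that factors through $D'$, and this extension is non-zero on $I_2$. If $I_2\cap D_M$ were zero, then $\psi$ would also have an extension vanishing on $I_2$, contradicting Lemma \ref{free}(1). So $I_2\cap D_M\ne0$. Finally, $I_2$ lies over $\Fix(M)$ because $\ol{CL}$ does. Hence $I_2\cap D_M\subseteq I'\cap A(M)$.
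\end{proof}

\begin{Pro}\label{supplement}
Let $\Ga_0\ge N'$ be a normal subgroup of finite index in $\Ga$, with $\Ga_0/N'$ finitely generated. Let $I\ne0$ be a subquotient lying over $\Fix_{N'}(\Ga_0)$. Then there are a non-zero ideal $I_1\subseteq I$ and a subgroup $N\le M\le\Ga_0$ such that
\[
MN'=\Ga_0\qquad\text{and}\qquad A_D(M)\ne0,
\]
where $D$ is the image of $C^*(\Ga)$ in $\mathcal M(I_1)$.
\end{Pro}

\begin{proof}
Let $\gamma_1,\dots,\gamma_m$ generate $\Ga_0$ modulo $N'$. By Lemma \ref{fixed}(2), the set $\Fix_{N'}(\Ga_0)=\bigcap_i\Fix_{N'}(\gamma_i)$ is a countable union of locally closed sets $Y_k\subseteq X_{N'}$. The sets
\[
W_k=\{\sigma\in\widehat I:\sigma(1_{Y_k})\ne0\}
\]
cover $\widehat I$. So some $W_k$ is dense in the spectrum of a non-zero ideal $I_1$. Let $D$ be as in the statement, and let $X_1=\Prim D_{N'}$, a closed invariant subset of $X_{N'}$.

If $\sigma\in W_k\cap\widehat{I_1}$, then the non-zero projection $\sigma(1_{\Ga Y_k})$ commutes with $\Ga$, so it equals $1$. These representations are jointly faithful on $D$. Therefore $\Ga(Y_k\cap X_1)$ is dense in $X_1$. Since $\Ga_0$ fixes $Y_k$ pointwise, this set is a finite union of translates of the locally closed set $Y_k\cap X_1$. So $Y_k\cap X_1$ has non-empty interior in $X_1$. This interior defines a non-zero ideal $I'$ of $D_{N'}$, all of whose irreducible representations are fixed by $\Ga_0$.

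By Lemma \ref{detect}, $C=I'\cap A(M_0)\ne0$ for some $N\le M_0\le N'$. Let $\sigma$ be an irreducible representation of $C$ that restricts on $N$ to a multiple of an irreducible representation $\rho$. Extending a pure state, we find an irreducible representation $\sigma'$ of $I'$ whose restriction to $N$ contains $\rho$. By irreducibility, this restriction is a direct sum of $N'$-conjugates of $\rho$. Since $\gamma_i$ fixes $\sigma'$, the conjugate of $\rho$ by $\gamma_i$ is one of them. So some element of $\gamma_iN'$ fixes $\rho$.

Apply Proposition \ref{baire} successively with $T=\gamma_1N',\dots,\gamma_mN'$. We obtain elements $g_i\in\gamma_iN'$ and a non-zero ideal of $C$ lying over $\bigcap_i\Fix(g_i)$. This ideal is contained in $A(M)$ for $M=\langle M_0,g_1,\dots,g_m\rangle$.
\end{proof}

\begin{Pro}\label{cut}
Assume $(\mathrm H_N)$. Let $\Ga_0\ge N'$ be a normal subgroup of finite index in $\Ga$, and let $N\le M\le\Ga_0$ satisfy $MN'=\Ga_0$. Then, in every quotient $D$ of $C^*(\Ga)$, the ideal generated by $A(M)$ is admissible.
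\end{Pro}

\begin{proof}
\emph{A finite family of kernels.} If $M\le M_1\le\Ga_0$, then $M_1=M(M_1\cap N')$. The group $M_1\cap N'$ is normalized by $M_1$. It is also normalized by $N'$, because it contains $N$ and $N'/N$ is abelian. So it is normal in $\Ga_0$, and has only finitely many conjugates in $\Ga$. This applies in particular to
\[
K_t=\langle M,tMt^{-1}\rangle\cap N'\qquad(t\in\Ga).
\]
Fix a finite symmetric set $S\subseteq\Ga$ containing the identity $e$. Let $\mathcal K$ be the set of all non-empty products of $\Ga$-conjugates of the groups $K_t$, $t\in S$. It is finite, and closed under products and conjugation. Put
\[
\mathcal L=\{MK:K\in\mathcal K\}.
\]
For $M_1=MK\in\mathcal L$, we have $M_1\cap N'=K_eK\in\mathcal K$. Also $M_1K'\in\mathcal L$ for every $K'\in\mathcal K$.

\emph{The subalgebra $E_S$.} Call a pair $(M_1,t)$ \emph{compatible} if both $M_1$ and $t^{-1}M_1t$ belong to $\mathcal L$. Let $E_S$ be the closed span of the spaces $A(M_1)t$ over all compatible pairs. It is self-adjoint, since $(A(M_1)t)^*=A(t^{-1}M_1t)t^{-1}$.

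For compatible pairs $(M_1,t)$ and $(M_2,u)$, formula \eqref{mult} gives
\begin{equation}\label{product}
A(M_1)t\cdot A(M_2)u\subseteq A(M_3)tu,\qquad M_3=\langle M_1,tM_2t^{-1}\rangle.
\end{equation}
Put $M_1'=t^{-1}M_1t$. Both $M_1'$ and $M_2$ contain $M$, so
\[
t^{-1}M_3t=M_1'\,(M_2\cap N')=M_2\,(M_1'\cap N').
\]
It follows that
\[
M_3=M_1\cdot t(M_2\cap N')t^{-1},\qquad (tu)^{-1}M_3(tu)=u^{-1}M_2u\cdot u^{-1}(M_1'\cap N')u .
\]
Both groups belong to $\mathcal L$. Thus $(M_3,tu)$ is compatible, and $E_S$ is a $C^*$-algebra.

\emph{Cutting.} For $M_1\in\mathcal L$, let $r(M_1)$ be the number of members of $\mathcal K$ contained in $M_1$. This function is strictly increasing on $\mathcal L$, and $r(M_1)=r(t^{-1}M_1t)$ for a compatible pair. Let $E^j$ be the closed span of the spaces $A(M_1)t$ over the compatible pairs with $r(M_1)\ge j$. By \eqref{product}, the $E^j$ form a finite decreasing chain of ideals from $E_S$ to $0$.

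The algebra $E^j/E^{j+1}$ is the sum of the finitely many ideals generated by the images of the $A(M_1)$ with $r(M_1)=j$. Fix such an $M_1$, and let $L$ be its normalizer in $\Ga$. For a compatible pair $(M_2,u)$, two applications of \eqref{product} give
\[
A(M_1)\cdot A(M_2)u\cdot A(M_1)\subseteq A(M_4)u,
\]
where $(M_4,u)$ is compatible and both $M_4$ and $u^{-1}M_4u$ contain $M_1$. This space lies in $E^{j+1}$ unless $M_4=M_1$ and $u\in L$. Conversely, $(M_1,u)$ is compatible for all $u\in L$. So the hereditary subalgebra of $E^j/E^{j+1}$ generated by the image of $A(M_1)$ is a quotient of $\ol{A(M_1)L}$.

Since $M_1N'=\Ga_0$, we have $L\cap\Ga_0=M_1(L\cap N')$. Hence $(L\cap\Ga_0)/M_1$ is abelian and $L/M_1$ is virtually abelian. By Theorem \ref{abelianstep}, $\ol{A(M_1)L}$ is admissible.

\emph{Pasting.} Lemma \ref{permanence}(1) now shows that each $E^j/E^{j+1}$, and hence $E_S$, is admissible. The algebras $E_S$ increase with $S$, so $E=\ol{\bigcup_SE_S}$ is admissible. For $t\in S$ we have
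\[
A(M)tA(M)\subseteq A(MK_t)t,\qquad t^{-1}(MK_t)t=MK_{t^{-1}},
\]
so $A(M)tA(M)\subseteq E_S$. Therefore $\ol{A(M)DA(M)}$ is a hereditary subalgebra of $E$, and is admissible. It is Morita equivalent to the ideal of $D$ generated by $A(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{descent}]
By \eqref{union} and Lemma \ref{permanence}(1), we may assume that $\Ga/N'$ is finitely generated. Quotients of $N'$-tame subquotients are $N'$-tame. By Lemma \ref{permanence}(2), it is thus enough to find a non-zero admissible ideal in a given non-zero $N'$-tame subquotient $I$.

Take $I_1$, $D$ and $M$ from Proposition \ref{supplement}. The ideal $J$ of $D$ generated by $A(M)$ is non-zero, and it is admissible by Proposition \ref{cut}. Since $I_1$ is essential in $D$, the ideal $J\cap I_1$ of $I$ is non-zero and admissible.
\end{proof}

\section{Nilpotent kernels and proof of the main result}\label{sec:proof}

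We shall lower the derived length by applying Theorem \ref{reduction} to the last two non-trivial terms of the derived series. The following case starts the induction.

\begin{Pro}\label{nilpotent}
If $\Ga$ has a normal subgroup $N$ of finite index that is nilpotent of class at most two, then $C^*(\Ga)$ is admissible.
\end{Pro}

\begin{proof}
We may assume that $\Ga$ is finitely generated. Then all its subgroups are finitely generated. We argue by induction on $[\Ga:N]$. By the ascending chain condition, we may also assume that the proposition holds for all proper quotients of $\Ga$. Let $D$ be a non-zero quotient of $C^*(\Ga)$. We must find a non-zero ideal of $D$ satisfying the UCT.

If $\Ga$ acts non-faithfully on some non-zero ideal, then that ideal is admissible by assumption. Otherwise, the open set $\{\sigma\in\widehat D:\sigma(g)\ne1\}$ is dense for each $g\ne e$. By Baire's theorem, the irreducible representations of $D$ that are injective on $\Ga$ are then jointly faithful. We assume this from now on.

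Let $Z$ be the centre of $N$, and write $D_Z=C(Y)$. Suppose that $Z$ is not central in $\Ga$. Then some point of $Y$ has stabilizer $L$ with $N\le L\ne\Ga$. Since $\Ga/N$ is finite, this point has an $L$-invariant open neighbourhood $U$ with $tU\cap U=\emptyset$ for $t\notin L$. The hereditary subalgebra generated by $C_0(U)$ is $\ol{C_0(U)L}$, which is an ideal of $D_L$. It is admissible by induction, and hence so is the ideal of $D$ it generates.

Now suppose that $Z$ is central in $\Ga$. Let $T$ be the normal subgroup of all elements that centralize a subgroup of finite index in $N$. Since $T$ is finitely generated, it is virtually abelian, and $N$ acts on it through a finite group. Let $\IE_1\colon D_T\to D_T$ be the average over this finite group. Then $\Phi=\IE_1\circ\IE$ is a faithful positive map on $D_T\rtimes(\Ga,T)$. We claim that $D$ is graded by $\Ga/T$.

Let $\sigma$ be an irreducible representation of $D$ that is injective on $\Ga$. Then $Z$ acts by an injective character $\chi$. Let $\psi$ be a state of $\sigma(D)$ invariant under conjugation by $N$. For $n\in N\setminus Z$, choose $m\in N$ with $[m,n]\ne e$. Then $\psi(n)=\chi([m,n])\psi(n)$, so $\psi(n)=0$. Thus coset representatives of $N/Z$ give orthonormal vectors in the GNS space, and
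\[
\sum_{n\in N/Z}|\psi(ng)|^2\le1\qquad(g\in\Ga).
\]
Suppose that $\psi(g)\ne0$. Since $\psi([m,g]g)=\psi(g)$ for all $m\in N$, there are only finitely many cosets $[m,g]Z$. So $[m,g]\in Z$ for all $m$ in a subgroup of finite index in $N$. For these $m$ we get $\chi([m,g])=1$, that is, $[m,g]=e$. Hence $g\in T$.

Let $\Av_i$ denote the averages of the conjugation action over a two-sided F\o lner sequence in $N$. Every cluster point of a sequence $\psi_i\circ\Av_i$, with $\psi_i$ states of $\sigma(D)$, is an invariant state. The preceding paragraph therefore gives $\|\Av_i(\sigma(g))\|\to0$ for $g\notin T$. For $g\in T$, the averages converge to $\sigma(\IE_1(g))$. Writing $q\colon D_T\rtimes(\Ga,T)\to D$ for the quotient map, we obtain by density
\[
\Av_i(\sigma(q(a)))\to\sigma(\Phi(a))\qquad\text{for all }a\in D_T\rtimes(\Ga,T).
\]
If $a\ge0$ and $q(a)=0$, then $\sigma(\Phi(a))=0$ for every such $\sigma$. So $\Phi(a)=0$ and $a=0$. This proves the claim.

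If $F/T$ is finite, then $F$ is virtually abelian and $D_F$ is of type I. By Theorem \ref{HK}, $D$ satisfies the UCT.
\end{proof}

\begin{Lem}\label{tamenil}
Let $N\lhd L$ be nilpotent of class at most two, with $L/N$ finitely generated and amenable. Let $I$ be a non-zero $N$-tame subquotient of $C^*(L)$. Then there are a normal subgroup $L_1$ of finite index in $L$ and a non-zero ideal of $I$ on which $[[L_1,L_1],N]$ acts trivially.
\end{Lem}

\begin{proof}
Let $I$ lie over $\Fix(L_0)$, where $L_0\ge N$ is normal and of finite index in $L$. Let $P\in\Fix(L_0)$, and let $\rho$ be an irreducible representation of $N$ with kernel $P$. The centre of $\rho(N)$ consists of scalars. So the quotient $V$ of $\rho(N)$ by its scalars is abelian, and its commutator bicharacter is non-degenerate. By \cite{Sla}, the corresponding twisted group algebra of $V$ is simple, and hence equals $B=C^*(N)/P$. In particular $\Mloc(B)=B$.

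The group $L_0$ acts on $B$ and on $V$, which we write additively. By Lemma \ref{fixed}(3), each $g\in L_0$ acts on $B$ as $\Ad w$ for a unitary $w\in B$. Let $(w_v)_{v\in V}$ be the Fourier coefficients of $w$ for the canonical trace. The relations $\rho(gng^{-1})w=w\rho(n)$ show that $|w_v|$ is constant on the cosets of $(g-1)V$. These coefficients are square-summable and not all zero. So $(g-1)V$ is finite.

Let $g_1,\dots,g_m$ generate $L_0$ modulo $N$. Then $W=\sum_i(g_i-1)V$ is finite, and $V_0=\bigcap_i\ker(g_i-1)$ has finite index in $V$. For every $g\in L_0$, the map $g-1$ belongs to the finite set $\operatorname{Hom}(V/V_0,W)$. Hence $L$ has a normal subgroup $L_1$ of finite index, with $N\le L_1\le L_0$, that acts trivially on $V$. Each $g\in L_1$ then acts on $\rho(N)$ by multiplication with a character of $V$. Such automorphisms commute with each other. So $[[L_1,L_1],N]$ is trivial modulo $P$.

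For each of the countably many normal subgroups $L_1\ge N$ of finite index in $L$, let $X(L_1)$ be the set of primitive ideals of $C^*(N)$ modulo which $[[L_1,L_1],N]$ is trivial. These sets are closed and $L$-invariant, and we have shown that they cover $\Fix(L_0)$. For $\sigma\in\widehat I$, some projection $\sigma(1_{X(L_1)})$ is therefore non-zero, and so equals $1$ by invariance. Thus $\widehat I$ is covered by the closed sets
\[
\{\sigma:\sigma \text{ is trivial on }[[L_1,L_1],N]\}.
\]
By Baire's theorem, one of them has non-empty interior.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show that $C^*(\Ga)$ is admissible. By Lemma \ref{permanence}(1), we may assume that $\Ga$ is virtually solvable. So $\Ga$ has a normal subgroup $\Ga_0$ of finite index whose $\ell$-th derived subgroup $\Ga_0^{(\ell)}$ is trivial. We use induction on $\ell$, for all such countable groups at once. If $\ell\le1$, then $C^*(\Ga)$ is of type I. Let $\ell\ge2$.

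We first reduce to the case where $\Ga_0^{(\ell-1)}$ is central in $\Ga_0$. Put $N=\Ga_0^{(\ell-1)}$, an abelian normal subgroup of $\Ga$. Let $N\le L\le\Ga$, and let $I$ be a subquotient of $C^*(L)$ lying over $\Fix(L_0)$, where $L_0$ is normal and of finite index in $L$. We may take $L_0\le\Ga_0$. Here $\Fix(L_0)$ is the set of $L_0$-invariant characters of $N$, so $[L_0,N]$ acts trivially on $I$. Thus $I$ is a subquotient of $C^*(L/[L_0,N])$. The image of $L_0$ in this group has finite index, and its $(\ell-1)$-st derived subgroup is central in it. Hence, by Theorem \ref{reduction}, it suffices to treat the special case.

Assume then that $\Ga_0^{(\ell-1)}$ is central in $\Ga_0$. If $\ell=2$, Proposition \ref{nilpotent} applies. Let $\ell\ge3$, and now put $N=\Ga_0^{(\ell-2)}$. This group is nilpotent of class at most two. By Theorem \ref{reduction}, it remains to verify $(\mathrm H_N)$. By \eqref{union} and Lemma \ref{permanence}, it is enough to find a non-zero admissible ideal in each non-zero $N$-tame subquotient $I$ of $C^*(L)$, where $N\le L\le\Ga$ and $L/N$ is finitely generated.

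Lemma \ref{tamenil} provides a normal subgroup $L_1$ of finite index in $L$, which we may shrink to lie in $\Ga_0$, and a non-zero ideal $I_1\subseteq I$ that is a subquotient of $C^*(L/[[L_1,L_1],N])$. Since $\ell\ge3$, we have $L_1^{(\ell-2)}\subseteq[L_1,L_1]\cap N$. Therefore
\[
L_1^{(\ell-1)}\subseteq[[L_1,L_1],N].
\]
So the image of $L_1$ in this quotient group has derived length at most $\ell-1$, and $I_1$ is admissible by the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), choose a countable $\Ga$-invariant group $\Lambda$ of unitaries generating the unitization of $C_0(Y)$. Then $\Lambda\rtimes\Ga$ is virtually solvable, and $C_0(Y)\rtimes\Ga$ is a subquotient of $C^*(\Lambda\rtimes\Ga)$. It is admissible by Theorem \ref{main} and Lemma \ref{permanence}(1).

For (2), Schafhauser \cite{Sch} proved that a separable exact $C^*$-algebra satisfying the UCT and having a faithful amenable tracial state embeds into a simple unital AF-algebra. Traces on nuclear algebras are amenable. By amenability of $\Ga$, every non-zero quotient of $C^*(\Ga)$ has a state invariant under conjugation by $\Ga$. This state is a trace, and it is faithful if the quotient is simple.
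\end{proof}

\begin{Rem}\label{limits}
The induction in the proof of Theorem \ref{main} needs an abelian normal subgroup to start from. It does not cover all elementary amenable groups. For example, if $N$ is an arbitrary locally finite group and $\Ga/N\cong\IZ$, then Theorem \ref{reduction} reduces the question for $\Ga$ to $N$-tame subquotients, but we do not know whether these satisfy the UCT.
\end{Rem}

\begin{thebibliography}{DGWY23}

\bibitem[AS94]{AS} R.~J. Archbold and J.~S. Spielberg, \emph{Topologically free actions and ideals in discrete $C^*$-dynamical systems}, Proc. Edinburgh Math. Soc. 37 (1994), 119--124.

\bibitem[BL17]{BL} S.~Barlak and X.~Li, \emph{Cartan subalgebras and the UCT problem}, Adv. Math. 316 (2017), 748--769.

\bibitem[CM84]{CM} A.~L. Carey and W.~Moran, \emph{Characters of nilpotent groups}, Math. Proc. Cambridge Philos. Soc. 96 (1984), 123--137.

\bibitem[CEO04]{CEO} J.~Chabert, S.~Echterhoff and H.~Oyono-Oyono, \emph{Going-down functors, the K\"unneth formula, and the Baum--Connes conjecture}, Geom. Funct. Anal. 14 (2004), 491--528.

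\bibitem[DGWY23]{DGWY} J.~Deng, L.~Guo, Q.~Wang and G.~Yu, \emph{Higher index theory for spaces with an FCE-by-FCE structure}, arXiv preprint, 2023.

\bibitem[DWY23]{DWY} J.~Deng, Q.~Wang and G.~Yu, \emph{The coarse Baum--Connes conjecture for certain relative expanders}, Adv. Math. 424 (2023).

\bibitem[Dix77]{Dix} J.~Dixmier, \emph{$C^*$-algebras}, North-Holland, Amsterdam, 1977.

\bibitem[EG16]{EG} C.~Eckhardt and E.~Gillaspy, \emph{Irreducible representations of nilpotent groups generate classifiable $C^*$-algebras}, M\"unster J. Math. 9 (2016), 253--261.

\bibitem[EGM19]{EGM} C.~Eckhardt, E.~Gillaspy and P.~McKenney, \emph{Finite decomposition rank for virtually nilpotent groups}, Trans. Amer. Math. Soc. 371 (2019), 3971--3994.

\bibitem[Gli62]{Glimm} J.~Glimm, \emph{Families of induced representations}, Pacific J. Math. 12 (1962), 885--911.

\bibitem[Gre78]{Green} P.~Green, \emph{The local structure of twisted covariance algebras}, Acta Math. 140 (1978), 191--250.

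\bibitem[HK01]{HK} N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001), 23--74.

\bibitem[How77]{Howe} R.~Howe, \emph{On representations of discrete, finitely generated, torsion-free, nilpotent groups}, Pacific J. Math. 73 (1977), 281--305.

\bibitem[Kis81]{Kis} A.~Kishimoto, \emph{Outer automorphisms and reduced crossed products of simple $C^*$-algebras}, Comm. Math. Phys. 81 (1981), 429--435.

\bibitem[KM18]{KM} B.~K. Kwa\'sniewski and R.~Meyer, \emph{Aperiodicity, topological freeness and pure outerness: from group actions to Fell bundles}, Studia Math. 241 (2018), 257--303.

\bibitem[MN06]{MN} R.~Meyer and R.~Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006), 209--259.

\bibitem[OP82]{OP} D.~Olesen and G.~K. Pedersen, \emph{Applications of the Connes spectrum to $C^*$-dynamical systems, III}, J. Funct. Anal. 45 (1982), 357--390.

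\bibitem[PR89]{PR} J.~A. Packer and I.~Raeburn, \emph{Twisted crossed products of $C^*$-algebras}, Math. Proc. Cambridge Philos. Soc. 106 (1989), 293--311.

\bibitem[Ped78]{Ped} G.~K. Pedersen, \emph{Approximating derivations on ideals of $C^*$-algebras}, Invent. Math. 45 (1978), 299--305.

\bibitem[RS87]{RS} J.~Rosenberg and C.~Schochet, \emph{The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized $K$-functor}, Duke Math. J. 55 (1987), 431--474.

\bibitem[Sch20]{Sch} C.~Schafhauser, \emph{Subalgebras of simple AF-algebras}, Ann. of Math. 192 (2020), 309--352.

\bibitem[STW25]{STW} C.~Schafhauser, A.~Tikuisis and S.~White, \emph{Nuclear $C^*$-algebras: 99 problems}, arXiv:2506.10902.

\bibitem[Sla72]{Sla} J.~Slawny, \emph{On factor representations and the $C^*$-algebra of canonical commutation relations}, Comm. Math. Phys. 24 (1972), 151--170.

\bibitem[TWW17]{TWW} A.~Tikuisis, S.~White and W.~Winter, \emph{Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. 185 (2017), 229--284.

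\bibitem[Tu99]{Tu} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory 17 (1999), 215--264.

\end{thebibliography}

\end{document}
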